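\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={160mm,245mm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ic}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\newcommand{\sfa}{\mathsf a}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Jb}{\bar J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The dynamical six-vertex model and the stochastic heat equation}
\author{Claude}
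\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We let the height function of the six-vertex model with weights $a=b=1\le c$ evolve by an arbitrary local, reversible, single-flip dynamics. For every $c\ge1$ and every non-zero, non-frozen slope, we prove that the displacement of the stationary interface converges under diffusive scaling to that of the additive stochastic heat equation in $2+1$ dimensions. The mobility is given by the Green--Kubo variational formula and is strictly positive. The stiffness matrix is positive definite and does not depend on the flip rates. The proof uses no gradient condition, no spectral gap estimate and no rate of decay of correlations.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a dynamical scaling limit for a discrete $(2+1)$-dimensional interface, the height function of the six-vertex model. According to Spohn's picture of reversible interface motion \cite{Sp}, the equilibrium fluctuations of a rough interface should be described at large scales by
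\begin{equation}\label{eq:SHE}
\partial_t\phi=\mu\,\nabla\cdot\Sigma\nabla\phi+\sqrt{2\mu}\,\xi .
\end{equation}
Here $\xi$ is space-time white noise. The mobility $\mu>0$ depends on the dynamics, while the stiffness $\Sigma>0$ depends only on the Gibbs measure.

Cannizzaro, Giles and Toninelli \cite{CGT} recently constructed the dynamical bead model, conjectured \eqref{eq:SHE} for it, and computed its diffusivity. Their computation rests on a \emph{gradient condition}: colliding beads push each other by opposite amounts, so the volume under the interface has no drift. The single-flip dynamics that motivate the bead model have no such cancellation, and for them even the positivity of $\mu$ is unclear. We obtain \eqref{eq:SHE} for the displacement of the interface in this non-gradient setting.

\subsubsection*{Flip dynamics of the six-vertex model.}
The heights are indexed by $\Z^2$ and change by $\pm\frac12$ along each edge. A plaquette has weight $c$ if the height is constant along both of its diagonals, and weight $1$ otherwise. The dynamics turns local minima into local maxima and back. The case $c=1$ is square ice, and $c=\sqrt2$ is the free-fermion point. The flat interface has a roughening transition at $c=2$ and is localised for $c>2$, see \cite{GP}. Our result covers tilted interfaces on both sides of the transition.

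\subsubsection*{Gradient interfaces, tilings and the free field.}
Equation \eqref{eq:SHE} was derived in \cite{GOS} for Ginzburg--Landau $\nabla\phi$ models with uniformly convex potential; see also \cite{FS,NS,AW}. In those models the heights are real and the gradient condition holds automatically. For discrete heights, Laslier and Toninelli \cite{LT} proved a hydrodynamic limit for a lozenge dynamics with long jumps, chosen so as to be of gradient type. For single flips, the available results concern mixing times, see \cite{AT} and the references there. The usual approach to non-gradient systems is Varadhan's decomposition of closed forms \cite{Va,BS}. It relies on a sharp spectral gap and on product or strongly mixing measures, and neither is at hand here.

On the static side, convergence of the six-vertex height to the Gaussian free field is known at zero slope \cite{DKLM,OAI}, see also \cite{ADHLM}, and for tilted states close to the free-fermion point \cite{GMT}. Strict convexity of the surface tension for $c\ge1$ is proved in \cite{LaT}. We do not use these results.

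\subsubsection*{Results and method.}
The main result is Theorem~\ref{thm:main}. Its proof has three ingredients.

First, we show that $\mu>0$. Borodin and Bufetov \cite{BB} found an irreversible chain that preserves the six-vertex measure on the torus (see \cite{To} for dimers), and conjectured that it has a non-trivial drift. We break its jumps into single flips, which gives a divergence-free flow of finite energy. We prove that the drift is non-zero by comparing the interface with its mirror image. Thomson's principle then gives $\mu>0$.

Second, we replace Varadhan's decomposition by a Perron--Frobenius argument. For a suitable choice of rates, the Hodge Laplacian on one-forms over configuration space has non-positive off-diagonal entries. Its translation-invariant kernel is therefore one-dimensional, and second-order perturbation theory around this kernel gives the scaling limit. This can be seen as a discrete version of the Helffer--Sj\"ostrand representation used in \cite{NS,GOS}. The expansion of the Laplacian is a combinatorial Bochner formula in the sense of \cite{Fo}.

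Third, we show that $\Sigma$ is non-degenerate. If it were not, the flow could tilt the interface cheaply in infinitely many rational directions. Cluster swapping \cite{Sh} converts such tilts into non-contractible level lines on a torus, and lines with different directions cannot coexist.

\subsection{Notation}
We write $\Lambda_N=[-N,N]^2\cap\Z^2$ and $\nu(F;A)=\int_AF\,\dd\nu$. The configuration $\eta$ seen from $x$ is $\tau_x\eta$. A function is \emph{local} if it depends on finitely many edges. Scalar products are antilinear in the first argument. Constants $C,\kappa>0$ may change from line to line.

\section{The model and main results}

\subsection{The (static) six-vertex model}
Fix $c\ge1$.

\begin{definition}
A \emph{height function} is a map $h:\Z^2\to\frac12\Z$ with $h(0)\in\Z$ and $|h(x)-h(y)|=\frac12$ for all neighbours $x,y$. We denote by $\eta$ the collection of its increments along edges. The weight $w(\eta)$ is the product over plaquettes of $c$ if $h$ is constant along both diagonals, and of $1$ otherwise.
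\end{definition}

We use $h$ and $\eta$ interchangeably. We call $\eta'$ a \emph{finite modification} of $\eta$ if they differ on finitely many edges. In that case $w(\eta')/w(\eta)$ is well defined. A probability measure is \emph{Gibbs} if its conditional laws in finite boxes are proportional to $w$. A translation-invariant measure has \emph{slope} $p$ if almost surely $h(x)=p\cdot x+o(|x|)$. The non-frozen slopes form the square $\cP=(-\frac12,\frac12)^2$.

For $L$ even and $q\in\Z^2\cap L\cP$, let $\pi_{L,q}$ be the measure proportional to $w$ on the configurations of the $L\times L$ torus with $h(x+Le_i)=h(x)+q_i$. Let $Z_L(q)$ be its partition function.

\begin{proposition}\label{prop:unique}
For $p\in\cP\setminus\{0\}$ there is exactly one translation-invariant Gibbs measure $\pi_p$ of slope $p$. It is ergodic, and $\pi_{L,q}\to\pi_p$ as $L\to\infty$ and $q/L\to p$.
\end{proposition}

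\subsection{The flip dynamics}
If $x$ is a local minimum or maximum of $h$, let $\eta^x$ be obtained by raising or lowering $h(x)$ by one. Fix a local function $r\ge0$ that is positive exactly when the origin is a local extremum. Set $r_x=r\circ\tau_x$ and assume detailed balance,
\[
w(\eta)r_x(\eta)=w(\eta^x)r_x(\eta^x).
\]
The heat-bath and Metropolis rates are examples. We do not assume that the rates are attractive. The generator $\cL F=\sum_xr_x(F(\eta^x)-F(\eta))$ defines a Feller process with semigroup $P_t$. Every Gibbs measure $\pi$ is reversible for it, and local functions form a core in $L^2(\pi)$ \cite[Theorem I.3.9 and Proposition IV.4.1]{Li}.

Let $A_x$ be the event that $x$ is a local minimum, and on $A_x$ set $\nabla_xF=F(\eta^x)-F(\eta)$. For local $f$, the formal sum $\Gamma_f=\sum_xf\circ\tau_x$ has a well-defined gradient. The \emph{Green--Kubo mobility} is
\begin{equation}\label{eq:mu}
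\mu(p)=\inf_{f\text{ local}}\pi_p\big(r\,(1+\nabla_0\Gamma_f)^2;A_0\big).
\end{equation}

\subsection{Main results}
Start the dynamics from $\pi_p$. The displacement $h_t(x)-h_0(x)$ is the signed number of flips at $x$. Up to a sign, it is the analogue of the current studied in \cite{CGT}. For $f\in C_c^\infty(\R^2)$ put
\[
X_t^\eps(f)=\eps^2\sum_{x}f(\eps x)\big(h_{t/\eps^2}(x)-h_0(x)\big).
\]
With $G_t=e^{t\mu\nabla\cdot\Sigma\nabla}$, the displacement $\phi_t-\phi_0$ of the stationary solution of \eqref{eq:SHE} is
\begin{equation}\label{eq:limit}
X_t(f)=\sqrt{2\mu}\int_{-\infty}^t\int_{\R^2}\big(G_{t-s}f-\ic_{s<0}\,G_{-s}f\big)(x)\,\xi(\dd s,\dd x).
\end{equation}

\begin{theorem}\label{thm:main}
Let $c\ge1$ and $p\in\cP\setminus\{0\}$. There is a positive definite matrix $\Sigma=\Sigma(c,p)$ such that, for every choice of rates as above:
\begin{enumerate}
\item[(i)] the mobility $\mu=\mu(p)$ is strictly positive;
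\item[(ii)] for all $f_1,\dots,f_m\in C_c^\infty(\R^2)$, the processes $X^\eps(f_i)$ converge jointly in law, locally uniformly in time, to the processes $X(f_i)$ of \eqref{eq:limit}.
\end{enumerate}
\end{theorem}

A static variational formula for $\Sigma$ is given in Theorem~\ref{thm:static}.

\begin{remark}
If $\int f=0$, then as $t\to\infty$ the variable $X_t(f)/\sqrt2$ converges to the Gaussian free field of stiffness $\Sigma$, tested against $f$. By reversibility, $\operatorname{Var}X_t^\eps(f)\le2\operatorname{Var}_{\pi_p}(\eps^2\sum_xf(\eps x)h(x))$. Hence $\pi_p$ fluctuates at least as much as this free field. This also shows that the theorem cannot extend to the localised states with $p=0$ and $c>2$.
\end{remark}

\begin{remark}
Two expected statements are not proved here. The theorem concerns $h_t-h_0$, so it does not exclude that $h_0$ has additional fluctuations that stay frozen on the diffusive time scale. We also do not identify $\Sigma$ with the Hessian of the surface tension.
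\end{remark}

Reflecting or exchanging the axes if necessary, \emph{we assume from now on that $p_2>0$.}

\subsection*{Organization of the paper}
Section~\ref{sec:eq} contains equilibrium estimates and the cluster swapping inequality. In Section~\ref{sec:flow} we construct the flow and prove that $\mu>0$. In Section~\ref{sec:hodge} we prove the convergence, with some matrix $\Sigma\ge0$. Section~\ref{sec:stiff} shows that $\Sigma$ is independent of the rates and positive definite. Proposition~\ref{prop:unique} is proved in Appendix~\ref{app}, using only Sections~\ref{sec:eq} and~\ref{sec:flow}.

\section{Some equilibrium estimates}\label{sec:eq}

We collect here the static facts used later. They follow from convexity and planarity, and do not involve integrability.

\subsection{Concentration and surgery}
A \emph{run of length $R$} is a vertical segment of $R$ edges along which $h$ is monotone.

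\begin{lemma}\label{lem:azuma}
We have $\pi_{L,q}(|h(x)-h(0)-q\cdot x/L|\ge t)\le2e^{-2t^2/|x|_1}$.
\end{lemma}

\begin{proof}
Up to a constant, $w$ is the product of $c^{-(h(y)-h(z))^2}$ over diagonal pairs $y,z$. It therefore satisfies the FKG lattice condition. Fix $h(0)=0$ and reveal the heights along a shortest path to $x$. At each step there are at most two options. By Holley's inequality, the corresponding conditional laws satisfy $\nu^-\preceq\nu^+\preceq\nu^-+1$. Thus each increment of the Doob martingale of $h(x)$ lies in an interval of length one. The mean is $q\cdot x/L$ by translation invariance, and the Azuma--Hoeffding inequality applies.
\end{proof}

For $q/L$ near $p$, a given segment of length $R$ is therefore a run with probability at most $Ce^{-\kappa R}$. We call an ergodic Gibbs measure of slope $p$ \emph{tame} if it satisfies such a bound. By Lemma~\ref{lem:azuma} and Borel--Cantelli, any limit point of $\pi_{L,q}$ as $q/L\to p$ is a Gibbs measure of slope $p$. Almost all of its ergodic components are tame.

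\begin{lemma}\label{lem:surgery}
\emph{(a)} Let $h,g$ be height functions with $h(x)=p\cdot x+o(|x|)$, and let $B$ be a finite set. There is a height function $\tilde h$ that equals $g$ on $B$, equals $h$ outside a finite set, and lies between $h$ and $g$ everywhere.

\emph{(b)} Two height functions that differ on a finite set are joined by a sequence of flips at sites of that set.
\end{lemma}

\begin{proof}
(a) Let $g^+(x)=\min_{y\in B}(g(y)+\frac12|x-y|_1)$ and $g^-(x)=\max_{y\in B}(g(y)-\frac12|x-y|_1)$. Take $\tilde h=(h\vee g^-)\wedge g^+$. Since $p\in\cP$, we have $g^-\le h\le g^+$ outside a finite set.

(b) Call the two functions $h$ and $h'$. Among the sites where $h>h'$, one that maximises $h$ is a local maximum of $h$. Flipping such sites leads from $h$ to $h\wedge h'$. The same applies to $h'$.
\end{proof}

\subsection{Cluster swapping}\label{sec:swap}
We use a version of Sheffield's cluster swapping \cite{Sh}. It is a Wolff reflection \cite{Wo} of the difference of two heights, taken modulo $4$.

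Consider two configurations $\eta,\eta'$ and a spin field $\sigma$ with values in $\Z/4\Z$ and increments $\eta-\eta'$. On the torus this requires the two windings to agree modulo $4$. Let $D=h-h'$, normalised so that $D\equiv\sigma$. Sites with $\sigma=0$ are called \emph{walls}.

A plaquette is \emph{critical} if two opposite corners are walls and the other two are not. There are two cases. If the values of $D$ at the non-wall corners agree, the product of the two plaquette weights is $c^2$. If they differ by $2$, the product is $1$. In the first case we allow a \emph{bond} joining these two corners.

A \emph{decorated pair} consists of $\eta,\eta',\sigma$ and a set of bonds. A critical plaquette receives weight $c^2-1$ if it carries a bond and $1$ if it does not. Other plaquettes keep the product of their two weights. Summing over the bonds gives back $w(\eta)w(\eta')$.

A \emph{cluster} is a component of non-wall sites, connected through edges and bonds. For a cluster $C$, let $\beta_C$ equal $\eta-\eta'$ on the edges that touch $C$, and $0$ elsewhere. Then $\eta-\eta'=\sum_C\beta_C$. To \emph{swap} $C$ is to replace $(\eta,\eta')$ by $(\eta-\beta_C,\eta'+\beta_C)$, and $\sigma$ by $-\sigma$ on $C$.

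\begin{lemma}\label{lem:swap}
Swaps are commuting involutions on decorated pairs. They preserve the weights and the clusters.
\end{lemma}

\begin{proof}
Consider a plaquette that is not critical, or that carries a bond. All its non-wall corners lie in one cluster, so a swap either exchanges $\eta$ and $\eta'$ on the whole plaquette or does nothing there. In a critical plaquette without a bond, a swap reflects $D$ about the wall value at zero, one or two corners. The result is admissible and has weight $1$. Walls are never changed.
\end{proof}

On the torus, the \emph{class} $[\beta_C]\in\Z^2$ is the pair of periods of $\beta_C$. For a primitive vector $n\in\Z^2$, let $\cN_n$ be the number of clusters of class $\pm4n$. Let $\bP_q$ be the law of the decorated pair built from two independent samples of $\pi_{L,q}$. Set
\[
\Delta_{n}(q)=-\log\frac{Z_L(q+4n)Z_L(q-4n)}{Z_L(q)^2},\qquad n\in\Z^2 .
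\]

\begin{proposition}\label{prop:torus}
For $n$ primitive and $j\ge1$ we have $e^{-\Delta_{jn}(q)}\ge4^{-j}\,\bP_q(\cN_n\ge2j)$. Moreover, summing over primitive vectors up to sign,
\begin{equation}\label{eq:directions}
\sum_{\pm n}e^{-\Delta_n(q)}\le1 .
\end{equation}
\end{proposition}

\begin{proof}
We first show that, in any decorated pair, all non-zero classes equal $\pm4n$ for a single primitive $n$. Thicken the edges and bonds of each cluster $C$, and add the plaquettes whose four corners are in $C$. This gives disjoint connected subsurfaces of the torus.

Each boundary curve crosses edges that join $C$ to walls. At the $C$-ends of these edges $\sigma$ takes a single value, $1$ or $3$. Indeed, consecutive edges share a plaquette, and within it the relevant piece of $C$ lies on one side of the wall value. Represent $\sigma$ in $\{0,1,2,3\}$. Then $\beta_C$ is the gradient of $(\sigma-4)\ic_C$, plus four times the form that counts crossings of the curves of type $1$.

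A connected subsurface of the torus has either no non-contractible boundary curve, or two, with opposite primitive classes. So $[\beta_C]$ is zero or four times a primitive vector. Disjoint non-contractible simple curves are parallel, and the claim follows.

A swap reverses $[\beta_C]$ and preserves the sum of the two windings. Consider an orbit under swaps whose windings add up to $2q$. It contains pairs of windings $q\pm4jn$ exactly when $\cN_n=2m$ with $m\ge j$. Counting signs in each orbit gives
\[
e^{-\Delta_{jn}(q)}=\sum_{m\ge j}\bP_q(\cN_n=2m)\binom{2m}{m+j}\Big/\binom{2m}{m}.
\]
The ratio of binomials lies in $[4^{-j},1]$. The events $\{\cN_n>0\}$ are disjoint for different $\pm n$.
\end{proof}

\section{A divergence-free flow}\label{sec:flow}

In this section $\pi$ is a tame measure. We construct a flow $J$ along single flips, prove that its mean is positive, and deduce that the mobility is positive.

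\subsection{Forms}
A \emph{form} is a family $v=(v_x)_{x\in\Z^2}$, where $v_x$ is a function on $A_x$. Let $\mathbb H$ be the Hilbert space of forms with $\|v\|^2=\sum_x\pi(r_x|v_x|^2;A_x)<\infty$. The \emph{divergence} of $v$ is $\delta v=\sum_x\delta_xv$, where
\[
\delta_xv(\eta)=\begin{cases}-r_x(\eta)v_x(\eta)&\text{if $x$ is a local minimum,}\\ r_x(\eta)v_x(\eta^x)&\text{if $x$ is a local maximum,}\\0&\text{otherwise.}\end{cases}
\]
Detailed balance gives
\begin{equation}\label{eq:ibp}
\pi(F\,\delta_xv)=\pi(r_x\,\nabla_xF\;v_x;A_x),\qquad\cL=-\delta\nabla .
\end{equation}

Let $\mm=r\ic_{A_0}\pi$. For $g\in L^2(\mm)$ and $\zeta:\Z^2\to\mathbb C$, set $(\zeta\otimes g)_x=\zeta_x\,g\circ\tau_x$. We write $\delta_xg$ for $\delta_x(1\otimes g)$. A form is \emph{local} if it is a finite sum of forms $\zeta\otimes g$ with $g$ local and $\zeta$ finitely supported. Note that $\delta_xg$ depends on the rates only through the product $rg$.

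\subsection{Towers}
Call $x$ \emph{free} if $h(x-e_1)=h(x+e_1)$, and let $\varphi_x$ be the indicator of this event. At a free site, let $h^x$ be obtained by reflecting $h(x)$ about $h(x+e_1)$. This need not be a height function.

Let $W_x$ be the product of the weights of the two plaquettes that contain the edge $\{x,x+e_2\}$. We set $W_x=0$ if the increment along this edge is not $\pm\frac12$. Define
\[
U_x=\varphi_x\frac{W_x(h^x)}{W_x(h)},\qquad V_x=\varphi_x\frac{W_{x-e_2}(h^x)}{W_{x-e_2}(h)} .
\]
Finally, let $\gamma_x=\ic\{h(x)\ne h(x+e_1+e_2)\}-\ic\{h(x+e_1)\ne h(x+e_2)\}$.

The next identity is our only use of integrability. It is a form of Sutherland's commutation relation between the transfer matrix and the XXZ Hamiltonian \cite{Su}.

\begin{lemma}\label{lem:suth}
We have $U_x-V_{x+e_2}=(1-\frac{c^2}2)(\varphi_x-\varphi_{x+e_2})+\frac{c^2}2(\gamma_x-\gamma_{x-e_1})$.
\end{lemma}

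\begin{proof}
Both sides are invariant under $h\mapsto-h$, and both change sign when the two rows are exchanged. This leaves the following cases, in which we list the values of $2h$ up to a constant.
\[
\begin{array}{c|c|c|c|c}
\text{row of }x&\text{row of }x+e_2&U_x&V_{x+e_2}&\gamma_x-\gamma_{x-e_1}\\\hline
(0,1,2)&(1,2,3)\text{ or }(-1,0,1)&0&0&0\\
(0,\pm1,0)&(-1,0,1)&1&0&1\\
(0,-1,0)&(1,0,1)&c^2&0&2\\
(0,1,0)&(1,0,1)&c^{-2}&c^{-2}&0
\end{array}
\]
The identity holds in each line.
\end{proof}

A \emph{tower} of length $\ell\ge1$ is a sequence $h_0,\dots,h_\ell$ of height functions obtained by successive flips at $x,x+e_2,\dots,y=x+(\ell-1)e_2$. We call $x$ its \emph{bottom} and $y$ its \emph{top}. Its flips are either all upward or all downward, and the two adjacent columns contain runs of length $\ell-1$. For the $\ell-1$ inner edges, $W=1$ in both $h_0$ and $h_\ell$. We can therefore define the \emph{flux} of the tower by
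\[
\Phi=w(h_0)U_y(h_0)=w(h_\ell)V_x(h_\ell).
\]
In an intermediate $h_i$ only one inner edge can have $W\ne1$, so the ratios $\Phi/w(h_i)$ are uniformly bounded. Towers are the jumps of the chain of \cite{BB}.

Suppose that all runs are finite. If $U_y(h)>0$, then exactly one tower with top $y$ starts at $h$. Indeed, either $y$ is a local extremum, and the tower has length one, or $y-e_2$ has to be flipped first. In the second case $U_{y-e_2}(h)>0$, and we iterate. In the same way, if $V_x(h)>0$, exactly one tower with bottom $x$ ends at $h$.

\begin{definition}
For $\eta\in A_0$, let $w(\eta)r(\eta)J(\eta)$ be the total flux of the towers containing the step $\eta\to\eta^0$, minus that of the towers containing the step $\eta^0\to\eta$. Define $J^R$ in the same way, using only towers of length at most $R$. Set $\Jb=\int J\,\dd\mm$.
\end{definition}

Neither $rJ$ nor $\Jb$ depends on the rates. The function $J^R$ is local, has range $O(R)$, and is bounded by $CR^2$. The difference $J^{R+1}-J^R$ vanishes unless a run of length $R$ passes next to the origin. Since $\pi$ is tame,
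\begin{equation}\label{eq:quasi}
\|J-J^R\|\le Ce^{-\kappa R},\qquad\|\nabla_0\delta_xJ\|\le Ce^{-\kappa|x|}\qquad\text{in }L^2(\mm).
\end{equation}
The same bounds hold under $\pi_{L,q}$, uniformly for $L$ large and $q/L$ near $p$.

\begin{lemma}\label{lem:divfree}
If all runs are finite, then $\sum_x\nabla_y\delta_xJ=0$ for every $y$. On a large torus with $q/L$ near $p$, we have $\sum_x\delta_xJ=0$.
\end{lemma}

\begin{proof}
The quantity $w(\eta)\delta_xJ(\eta)$ is the flux that enters $\eta$ by a flip at $x$, minus the flux that leaves $\eta$ by a flip at $x$. Sum over $x\in\Lambda_N$. For towers contained in $\Lambda_N$, the intermediate visits cancel. So $\sum_{\Lambda_N}\delta_xJ$ equals $\sum_{\Lambda_N}(V_x-U_x)$, up to contributions of towers that cross the boundary. By Lemma~\ref{lem:suth}, the last sum is also a boundary term. For $N$ large, a flip at $y$ affects none of these terms. On the torus there is no boundary.
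\end{proof}

If each of $u,v$ is $J$ or a real local function, put
\[
C_{uv}(x)=\pi(\delta_0u\;\delta_xv)=\la u,\nabla_0\delta_xv\ra .
\]
These functions decay exponentially, and
\begin{equation}\label{eq:sumrule}
C_{uv}(x)=C_{vu}(-x),\qquad\sum_xC_{uJ}(x)=0 .
\end{equation}
Let $\zeta^N$ equal $1$ on $\Lambda_{2N}$, vanish outside $\Lambda_{4N}$, and be $C/N$-Lipschitz. By \eqref{eq:sumrule}, and because the dimension is two,
\begin{equation}\label{eq:bounded}
\pi\big(\delta(\zeta^N\otimes J)^2\big)=-\frac12\sum_{x,y}C_{JJ}(y-x)(\zeta^N_y-\zeta^N_x)^2\le C .
\end{equation}

\subsection{The drift and the mobility}

\begin{proposition}\label{prop:drift}
We have $\Jb>0$.
\end{proposition}

\begin{proof}
A \emph{split pair} is a pair $(h^+,h^-)$ of height functions on $\Z\times\Z_{\ge0}$ whose difference $D=h^+-h^-$ vanishes on the axis, except that $D(0)=\pm1$.

Consider a tower that flips the origin. Let $h^+$ be the upper half of its final configuration, and $h^-$ the mirror image of the lower half of its initial configuration. This is a split pair, and $D(0)$ is the direction of the tower. Inner edges have $W=1$ at both ends of the tower, so $w(h^+)w(h^-)=\Phi$.

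Conversely, every split pair with finite runs comes from exactly one tower. To find the upper half of the initial configuration, reflect $h^+$ at the origin, and then successively at each site above where the constraint is violated. The lower half of the final configuration is found in the same way from $h^-$.

Let $\mathbf M$ be the measure on split pairs obtained by sampling $h_0$ from $\pi$ and summing, with weights $\Phi/w(h_0)$, over the towers that start at $h_0$ and flip the origin. This measure is finite. By the Gibbs property of $\pi$ we have $\Jb=\int D(0)\,\dd\mathbf M$, and finite modifications transform $\mathbf M$ by the ratio of the weights $w(h^+)w(h^-)$.

Add bonds as in Section~\ref{sec:swap}, but now with walls $\{D=0\}$. Lemma~\ref{lem:swap} holds with the same proof. If the cluster $C$ of the origin is finite, swapping it gives a split pair of the same weight and the opposite $D(0)$. Hence
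\begin{equation}\label{eq:drift}
\Jb=\mathbf M\big(D(0)=1,\ |C|=\infty\big)-\mathbf M\big(D(0)=-1,\ |C|=\infty\big).
\end{equation}

Let $E_i$ be the event that $h(i,j)>h(i,-j)$ for all $j\ge1$. As $p_2>0$, this inequality holds for all large $j$. Apply Lemma~\ref{lem:surgery}(a) with $g(x)=h(0)+\frac12(x_2+|x_1|)$ and a large box $B$. It shows that almost every configuration has a finite modification that belongs to $E_0$ and in which the origin is the top of an upward tower. For this tower, $C$ contains the vertical half-axis. So the first term in \eqref{eq:drift} is positive.

Let $E$ be the event that $E_i$ occurs for only finitely many $i>0$. By Poincar\'e recurrence, $\pi(E\cap E_0)=0$. Finite modifications do not affect $E$, so the previous paragraph gives $\pi(E)=0$. The same holds for $i<0$. Thus almost surely $E_i$ and $E_{i'}$ occur for some $i<0<i'$. These two columns and a sufficiently high row form a path on which $D>0$. This path and the axis enclose the origin, so $C$ is finite if $D(0)=-1$. The second term in \eqref{eq:drift} therefore vanishes.
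\end{proof}

\begin{proposition}\label{prop:mu}
For every local $f$ we have $\la J,\nabla_0\Gamma_f\ra=0$. Consequently, the infimum \eqref{eq:mu} for the measure $\pi$ is at least $\Jb^2/\|J\|^2>0$.
\end{proposition}

\begin{proof}
Let $F_N=|\Lambda_N|^{-1}\sum_{x\in\Lambda_N}f\circ\tau_x-\pi(f)$. By \eqref{eq:ibp}, for large $N$,
\[
\la J,\nabla_0\Gamma_f\ra=\pi\big(F_N\,\delta(\zeta^N\otimes J)\big).
\]
The right side tends to zero, by the ergodic theorem and \eqref{eq:bounded}. It follows that $\Jb=\la J,1+\nabla_0\Gamma_f\ra\le\|J\|\,\|1+\nabla_0\Gamma_f\|$.
\end{proof}

The measure $\pi_p$ is tame, so this proves Theorem~\ref{thm:main}(i).

\section{From the Hodge Laplacian to the heat equation}\label{sec:hodge}

From now on $\pi=\pi_p$. In this section we prove Theorem~\ref{thm:main}(ii) for some matrix $\Sigma\ge0$.

Let $\omega\in L^2(\mm)$ be the projection of the constant $1$ on the orthogonal complement of $\{\nabla_0\Gamma_f:f\text{ local}\}$. Let $\Pi$ be the orthogonal projection on $\mathbb C\omega$. By \eqref{eq:mu} and Proposition~\ref{prop:mu},
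\begin{equation}\label{eq:omega}
\|\omega\|^2=\la1,\omega\ra=\mu>0,\qquad\Pi1=\omega,\qquad\la J,\omega\ra=\Jb .
\end{equation}

\subsection{The Hodge Laplacian}
Two local minima $x\ne y$ are never adjacent, and their flips commute. On $A_x\cap A_y$ define the \emph{curl} $d_{xy}v=\nabla_yv_x-\nabla_xv_y$. It vanishes on gradients and on the forms $\zeta\otimes1$. For local forms, define $\bH=\nabla\delta+d^*d$ by
\[
\la v,\bH v\ra=\pi(|\delta v|^2)+\sum_{\{x,y\}}\pi\big(r_xr_y|d_{xy}v|^2;A_x\cap A_y\big).
\]
We expand this expression for real $v$. The terms $\pi(\delta_xv\,\delta_yv)$ are of three kinds.

If $x=y$, we obtain $\pi\big(r_x\,(r_x(\eta)+r_x(\eta^x))\,v_x^2;A_x\big)$.

If $x$ and $y$ are adjacent, one of them is a maximum and the other a minimum. When $x$ is the maximum, the contribution of the pair is the integral of
\begin{equation}\label{eq:adjacent}
-2r_x(\eta)r_y(\eta)\,v_x(\eta^x)\,v_y(\eta).
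\end{equation}

In all other cases, we write the contribution of the pair as an integral over $\eta\in A_x\cap A_y$. Put $a=v_x(\eta)$, $a'=v_x(\eta^y)$, $b=v_y(\eta)$ and $b'=v_y(\eta^x)$. The four configurations $\eta,\eta^x,\eta^y,\eta^{xy}$ together give $2(\rho_0ab-\rho_1ab'-\rho_2a'b+\rho_3a'b')$, where
\begin{gather*}
\rho_0=r_x(\eta)r_y(\eta),\qquad\rho_1=r_x(\eta)r_y(\eta^x),\qquad\rho_2=r_x(\eta^y)r_y(\eta),\\
\rho_3=r_x(\eta^{xy})r_y(\eta^{xy})\,w(\eta^{xy})/w(\eta).
\end{gather*}
Adding the curl term $\rho_0(a'-a-b'+b)^2$, we get
\begin{equation}\label{eq:square}
\rho_0(a'-a)^2+\rho_0(b'-b)^2+2(\rho_3-\rho_0)a'b'-2(\rho_1-\rho_0)ab'-2(\rho_2-\rho_0)a'b .
\end{equation}
When $x$ and $y$ are far apart, the four $\rho_i$ coincide and only the two squares remain.

Identify $\mathbb H$ with $\ell^2(\Z^2)\otimes L^2(\mm)$ and take the Fourier transform in $x$. By the above, $\bH$ acts on the mode $e^{ik\cdot x}$ as
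\begin{equation}\label{eq:fibre}
H(k)=\mathcal A+\sum_ze^{ik\cdot z}T_z,\qquad\la g,\mathcal Ag\ra=\sum_{y\ne0}\mm\big(r_y|\nabla_yg|^2;A_y\big).
\end{equation}
The sum over $z$ is finite and the operators $T_z$ are bounded on $L^2(\mm)$. The operator $-\mathcal A$ generates a finite-range flip dynamics on $A_0$, with bounded rates and reversible measure $\mm$. Local functions are thus a core for it, again by \cite{Li}. Hence $\bH$ and $H(k)$ are essentially self-adjoint on local forms and local functions, respectively. They are non-negative. We write $Q_k(g)=\|H(k)^{1/2}g\|^2$.

\begin{lemma}\label{lem:inter}
For local $F$ we have $\nabla P_tF=e^{-t\bH}\nabla F$.
\end{lemma}

\begin{proof}
Let $v$ be a local form. Gradients have no curl, so \eqref{eq:ibp} gives
\[
\la\bH v,\nabla P_tF\ra=\la\nabla\delta v,\nabla P_tF\ra=-\la v,\nabla\cL P_tF\ra .
\]
By essential self-adjointness, $\nabla P_tF$ lies in the domain of $\bH$ and solves $\partial_tu=-\bH u$.
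\end{proof}

\subsection{Harmonic forms}
The next statement takes the place of Varadhan's decomposition.

\begin{theorem}\label{thm:kernel}
The kernel of $H(0)$ is $\mathbb C\omega$.
\end{theorem}

\begin{proof}
\emph{Reduction to special rates.} Let $\mathcal C$ be the space of $u\in L^2(\mm)$ such that $1\otimes u$ has zero curl. Let $\mathcal E\subset\mathcal C$ be the closure of $\{\nabla_0\Gamma_{\delta_0g}:g\text{ local}\}$. For real $u\in L^2(\mm)$ and local $g$,
\[
\la u,H(0)g\ra=\la u,\nabla_0\Gamma_{\delta_0g}\ra+\frac12\sum_{y\ne0}\mm\big(r_y\,d_{0y}(1\otimes u)\,d_{0y}(1\otimes g);A_y\big).
\]
Both terms are non-negative when $u=g$. The formula shows that $\mathcal C\cap\mathcal E^\perp\subset\ker H(0)$. Conversely, an element of the kernel is a limit of local functions $g_i$ with $Q_0(g_i)\to0$. It therefore lies in $\mathcal C$, and then in $\mathcal E^\perp$ by the same formula.

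In particular $\omega\in\ker H(0)$, and $\dim\ker H(0)=\dim\mathcal C/\mathcal E$. Changing the rates replaces the norm of $L^2(\mm)$ by an equivalent one, and changes neither $\mathcal C$ nor $\mathcal E$. It is thus enough to prove $\dim\ker H(0)\le1$ for the rates $r_x=(w(\eta^x)/w(\eta))^{1/2}$.

\emph{Positivity.} For these rates,
\[
\rho_0=\rho_3=\frac{\sqrt{w(\eta^x)w(\eta^y)}}{w(\eta)}\le\frac{\sqrt{w(\eta)w(\eta^{xy})}}{w(\eta)}=\rho_1=\rho_2
\]
by the FKG lattice condition. So the cross terms in \eqref{eq:adjacent} and \eqref{eq:square} all have non-positive coefficients. Thus $H(0)=\mathcal A+V-T$, where $V$ is a bounded function and $T$ is bounded, symmetric and positivity preserving.

It follows that $Q_0(|u|)\le Q_0(u)$. Hence the positive part of a real element of the kernel is again in the kernel. We show below that a non-negative element $u$ of the kernel is either zero almost everywhere or positive almost everywhere. Every real element then has a constant sign, so the dimension is at most one.

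Test the equation $H(0)u=0$ against $g_\eps=(1-u/\eps)^+$. This gives
\[
\sum_y\mm\big(-r_y\nabla_yu\,\nabla_yg_\eps;A_y\big)+\la Tu,g_\eps\ra=\la Vu,g_\eps\ra\le C\eps .
\]
Every term on the left is non-negative, and $g_\eps\to\ic\{u=0\}$. Call $(\eta,x)$ a \emph{marked configuration} if $\eta\in A_x$. Letting $\eps\to0$, we find that the property $u(\tau_x\eta)=0$ is almost surely invariant under the following two moves and their inverses:
\begin{enumerate}
\item flip a site that is neither $x$ nor a neighbour of $x$;
\item replace $(\eta,x)$ by $(\eta^x,y)$, where $y$ is a neighbour of $x$ and a local minimum of $\eta^x$.
\end{enumerate}

\emph{Irreducibility.} Fix a typical $h$ and consider all marked height functions $(\tilde h,x)$ with $\tilde h=h$ outside a finite set. By Lemma~\ref{lem:surgery}(b), those with the same label $(x,\tilde h(x))$ are connected by moves of type (1).

By Lemma~\ref{lem:surgery}(a), for every $x$ and every $a\in\frac12(x_1+x_2)+\Z$, we can arrange that $\tilde h=a+\frac12|\cdot-x|_1$ near $x$. A move of type (2) then joins the labels $(x,a)$ and $(y,a+\frac12)$, for any neighbour $y$ of $x$. This graph of labels is connected.

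So almost surely $u(\tau_x\eta)$ vanishes at all local minima or at none. The first alternative is a translation-invariant event, and $\pi$ is ergodic.
\end{proof}

\subsection{Homogenization}

\begin{proposition}\label{prop:homog}
There is a symmetric matrix $\Sigma\ge0$ with the following property. For all $k\in\R^2$ and all continuous $\psi:[0,\infty)\to\R$ vanishing at infinity,
\[
\psi\big(\eps^{-2}H(\eps k)\big)\longrightarrow\psi(\mu\,k\cdot\Sigma k)\,\Pi\qquad\text{strongly, as }\eps\to0 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:fibre}, the function $k\mapsto Q_k(u)$ is non-negative and its second derivatives are bounded by $C\|u\|^2$. Its square root is therefore Lipschitz:
\begin{equation}\label{eq:lip}
|Q_k(u)^{1/2}-Q_0(u)^{1/2}|\le C|k|\,\|u\| .
\end{equation}
Write $H(\eps k)=H_0+\eps H_1+\eps^2H_2+O(\eps^3)$, where $H_1,H_2$ are bounded and self-adjoint. For $g$ in the domain of $H_0$,
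\[
0\le\lim_{\eps\to0}\eps^{-2}Q_{\eps k}(\omega+\eps g)=Q_0(g)+2\operatorname{Re}\la H_1\omega,g\ra+\la\omega,H_2\omega\ra .
\]
Here we used $\la\omega,H_1\omega\ra=0$, which holds because $Q_k(\omega)$ is minimal at $k=0$. As in \cite{KV}, let $\|f\|_{-1}^2=\sup_g\{2\operatorname{Re}\la f,g\ra-Q_0(g)\}$. We have just shown that $\|H_1\omega\|_{-1}$ is finite and that
\[
\mu^2\,k\cdot\Sigma k:=\la\omega,H_2\omega\ra-\|H_1\omega\|_{-1}^2
\]
is a non-negative quadratic form in $k$.

Fix $\beta>0$ and $f\in L^2(\mm)$, and let $u_\eps=(\beta+\eps^{-2}H(\eps k))^{-1}f$. Then $\|u_\eps\|\le C$ and $Q_{\eps k}(u_\eps)\le C\eps^2$. By \eqref{eq:lip}, also $Q_0(u_\eps)\le C\eps^2$. Theorem~\ref{thm:kernel} implies that every weak limit point of $u_\eps$ has the form $\alpha\omega$. Testing the equation for $u_\eps$ against $\omega+\eps g$ gives
\[
\la\omega,f\ra=\la\beta\omega+H_1g+H_2\omega,u_\eps\ra+\eps^{-1}\la H_1\omega+H_0g,u_\eps\ra+O(\eps).
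\]
The second term is at most $C\|H_1\omega+H_0g\|_{-1}$ in absolute value. Take $g=-(\lambda+H_0)^{-1}H_1\omega$, and let $\eps\to0$ and then $\lambda\to0$. We obtain $\la\omega,f\ra=\alpha\mu(\beta+\mu\,k\cdot\Sigma k)$.

Thus the resolvents converge weakly to $(\beta+\mu\,k\cdot\Sigma k)^{-1}\Pi$. Equivalently, the spectral measure of every $f$ converges vaguely to the mass $\|\Pi f\|^2$ at the point $\mu\,k\cdot\Sigma k$. This proves the claim with weak convergence. Applying it to $\psi^2$ shows that the norms converge too.
\end{proof}

\subsection{Convergence of the displacement}
Extend the stationary process to all $t\in\R$. For a deterministic family of forms $u_s$, define $\int u_s\,\dd M_s$ as a compensated sum over flips. An upward flip at $(x,s)$ contributes $u_{s,x}(\eta_{s-})$, and a downward flip contributes $-u_{s,x}(\eta_s)$. This integral has variance $2\int\|u_s\|^2\dd s$.

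Let $v=\zeta\otimes1$ with $\zeta$ finitely supported. The process $\sum_x\zeta_x(h_t(x)-h_0(x))$ has drift $-\delta v$ and martingale part $\int v\,\dd M$. Put $F_t=-\int_0^tP_s\delta v\,\dd s$. Since $\nabla\delta v=\bH v$, Lemma~\ref{lem:inter} gives $\nabla F_t=e^{-t\bH}v-v$. Moreover $\|P_T\delta v\|_{L^2(\pi)}\le T^{-1/2}\|v\|$, by \eqref{eq:ibp} and the spectral theorem. So $P_TF_t\to0$ as $T\to\infty$.

Apply It\^o's formula to $F_{t-s}(\eta_s)$ on $[0,t]$, and to $P_{-s}F_t(\eta_s)$ on $(-\infty,0]$. We obtain the exact representation
\begin{equation}\label{eq:rep}
\sum_x\zeta_x\big(h_t(x)-h_0(x)\big)=\int_{-\infty}^t\big(e^{-(t-s)\bH}v-\ic_{s<0}\,e^{s\bH}v\big)\,\dd M_s .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii), with the matrix $\Sigma$ of Proposition~\ref{prop:homog}]
Take $\zeta=\eps^2f(\eps\,\cdot)$, so that $\|v\|\le C\eps$, and measure time in units of $\eps^{-2}$. For all $\lambda\ge0$ and $s>0$ we have $e^{-s\lambda}(1-e^{-t\lambda})\le t/s$. Hence the times before $-T$ contribute at most $Ct^2/T$ to the variance of \eqref{eq:rep}.

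Proposition~\ref{prop:homog}, Plancherel's identity and dominated convergence give, for every $s>0$,
\[
\big\|e^{-s\eps^{-2}\bH}v-\eps^2(G_sf)(\eps\,\cdot)\otimes\omega\big\|=o(\eps).
\]
The left side is also $O(\eps)$, locally uniformly in $s$. Consider now a linear combination of variables $X^\eps_t(f)$. Up to an error that is small in $L^2$, it is an integral against $\dd M$, over a bounded macroscopic time interval, of $\eps^2K_s(\eps\,\cdot)\otimes\omega$. Here $K$ is the corresponding combination of the kernels in \eqref{eq:limit}.

At the price of another small error, replace $\omega$ by a local function $g$. The jumps of the integral are then $O(\eps^2)$. By stationarity and the spatial ergodic theorem, its predictable bracket converges in $L^1$ to $2\|g\|^2\iint K^2$. The martingale central limit theorem applies. Letting $g\to\omega$ and $T\to\infty$ gives the convergence of finite-dimensional distributions.

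For tightness on $[0,T]$ we use the forward--backward decomposition of \cite{LZ}. Let $N$ be the martingale part of $X^\eps(f)$, and $\hat N$ that of the process reversed at time $T$. By reversibility the drifts cancel, and $X_t^\eps(f)=\frac12(N_t+\hat N_{T-t}-\hat N_T)$. Each of $N$ and $\hat N$ converges to a Brownian motion, by the argument just given with $g=1$.
\end{proof}

\section{The stiffness matrix}\label{sec:stiff}

It remains to show that $\Sigma$ does not depend on the rates and is positive definite. Both facts come from a static formula. For $n\in\R^2$ and $g$ real and local, set
\[
\sfa_n(g)=-\frac12\sum_x(n\cdot x)^2C_{JJ}(x)+2\sum_x(n\cdot x)\,C_{gJ}(x)+\sum_xC_{gg}(x).
\]

\begin{theorem}\label{thm:static}
We have $n\cdot\Sigma n=\Jb^{-2}\inf_g\sfa_n(g)$.
\end{theorem}

The right side involves only $\pi$ and the products $rJ$ and $rg$, so it does not depend on the rates. The next proposition says that $\sfa_n(g)$ bounds the cost of creating level lines in direction $n$.

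\begin{proposition}\label{prop:trial}
There is $C_*=C_*(c,p)$ with the following property. For every primitive $n\in\Z^2$ and every real local $g$, there are integers $j=j(L)\to\infty$ with $j\le L^{9/10}$ such that
\[
-\log\bP_q(\cN_n\ge2j)\le C_*\big(\sfa_n(g)+o(1)\big)j^2\qquad\text{as }L\to\infty,\ q/L\to p .
\]
\end{proposition}

We first use these two statements to finish the proof of the main theorem.

\begin{proof}[Proof that $\Sigma$ is positive definite]
By \eqref{eq:directions}, $\Delta_n\ge0$ for primitive $n$. Propositions~\ref{prop:torus} and~\ref{prop:trial} give
\[
\sum_{|i|<j}(j-|i|)\,\Delta_n(q+4in)=\Delta_{jn}(q)\le C_*\big(\sfa_n(g)+o(1)\big)j^2 ,
\]
uniformly over $|q-Lp|_\infty\le2L^{19/20}$. Sum over these $q$. On the left, every point of $B=\{q:|q-Lp|_\infty\le L^{19/20}\}$ receives total weight $j^2$. By Theorem~\ref{thm:static},
\[
\limsup_{L\to\infty}\frac1{|B|}\sum_{q\in B}\Delta_n(q)\le4C_*\Jb^2\,n\cdot\Sigma n .
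\]
Average \eqref{eq:directions} over $B$, and apply Jensen's inequality and Fatou's lemma. This yields
\[
\sum_{\pm n\text{ primitive}}\exp\big(-4C_*\Jb^2\,n\cdot\Sigma n\big)\le1 .
\]
Every line through the origin has infinitely many primitive vectors within a bounded distance. If $\Sigma$ had a kernel, the sum would therefore diverge.
\end{proof}

\subsection{The static formula}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
The operator $\nabla\delta$ acts on the mode $k$ as $K(k)u=\sum_xe^{ik\cdot x}\nabla_0\delta_xu$. Put $S_k(u)=\la u,K(k)u\ra$, so that $0\le S_k\le Q_k$ on local functions.

Let $\mathsf P$ be the orthogonal projection of $\mathbb H$ on the closure of the gradients of local functions. It commutes with translations. By Lemma~\ref{lem:inter} it also commutes with $e^{-t\bH}$, and $\nabla\delta=\mathsf P\bH$ on local forms. For almost every $k$ we therefore have $K(k)=\mathsf P(k)H(k)$, where $\mathsf P(k)$ is a projection that commutes with $H(k)$. In particular $S_k(u)=Q_k(\mathsf P(k)u)$. Recall also that $H(k)1=K(k)1$. The Cauchy--Schwarz inequality and the spectral theorem now give, for $t>0$,
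\begin{align}
|\la u,H(k)e^{-tH(k)}1\ra|^2&\le S_k(u)\,Q_k(e^{-tH(k)}1),\label{eq:low}\\
S_k(u)&\le Q_k(e^{-tH(k)}u)+2\int_0^t\|e^{-sH(k)}K(k)u\|^2\dd s .\label{eq:up}
\end{align}
By continuity these inequalities hold for all $k$. By \eqref{eq:quasi} they extend from local $u$ to $u=J+i\eps g$.

Take this $u$ and $k=\eps n$, and let $\alpha=\sum_x(n\cdot x)\nabla_0\delta_xJ$. Lemma~\ref{lem:divfree} and \eqref{eq:sumrule} give
\[
K(k)u=i\eps\big(\alpha+K(0)g\big)+O(\eps^2),\qquad\eps^{-2}S_k(u)\to\sfa_n(g).
\]
In particular $\sfa_n(g)\ge0$. Write $\lambda=\mu\,n\cdot\Sigma n$.

\emph{Lower bound.} Take $t=\eps^{-2}$ in \eqref{eq:low} and divide by $\eps^4$. By Proposition~\ref{prop:homog} and \eqref{eq:omega}, we obtain $\lambda^2e^{-2\lambda}\Jb^2\le\sfa_n(g)\,\mu\lambda e^{-2\lambda}$. Hence $\sfa_n(g)\ge\Jb^2\,n\cdot\Sigma n$.

\emph{Upper bound.} Fix $\rho>0$ and choose $g$ with $\sfa_n(g)\le\inf\sfa_n+\rho^2$. We have $\sfa_n(g)=\sfa_n(0)+2\la\alpha,g\ra+S_0(g)$. Perturbing $g$ therefore shows that $|\la\alpha+K(0)g,f\ra|\le\rho\,S_0(f)^{1/2}$ for all local $f$. Take $t=\theta\eps^{-2}$ with $\theta>0$. By \eqref{eq:lip},
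\[
|\la K(k)u,f\ra|\le\eps\rho\,Q_k(f)^{1/2}+C_g\eps^2\|f\|\le\eps(\rho+C_g\sqrt\theta)\big(Q_k(f)+t^{-1}\|f\|^2\big)^{1/2}.
\]
Since $2\int_0^te^{-2sx}\dd s\le3/(x+t^{-1})$ for $x\ge0$, the last term of \eqref{eq:up} is at most $3\eps^2(\rho+C_g\sqrt\theta)^2$. Divide \eqref{eq:up} by $\eps^2$, and let $\eps\to0$ and then $\theta\to0$. This gives $\sfa_n(g)\le\lambda\|\Pi J\|^2+3\rho^2$. Finally $\lambda\|\Pi J\|^2=\Jb^2\,n\cdot\Sigma n$, and $\rho$ is arbitrary.
\end{proof}

\subsection{Tilting the interface with the flow}
We build a tent-shaped profile on the torus by running the flow for a short time in each of many nested strips. The flow preserves equilibrium inside each strip, so every stage starts essentially from equilibrium.

\begin{proof}[Proof of Proposition~\ref{prop:trial}]
In this proof $\pi=\pi_{L,q}$. We call a quantity \emph{negligible} if it is $O(L^{-A})$ for every $A$. Set
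\[
R=\lceil\log^2L\rceil,\qquad N=R^2,\qquad M=\lfloor L/(10N)\rfloor,\qquad s=L^{-1/10},\qquad\tau=Ms .
\]
Let $\theta(x)\in(-L/2,L/2]$ represent $n\cdot x$ modulo $L$. As $n$ is primitive, each level set of $\theta$ has $L$ sites. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $i\ge1$ put
\[
\zeta_i(\theta)=\chi(|\theta|/N-2i),\qquad v^i=\zeta_i(\theta)\otimes J^R+\zeta_i'(\theta)\otimes g,\qquad B_i=\{|\theta|\ge(2i-\tfrac12)N\}.
\]
We call $\{2iN\le|\theta|\le(2i+1)N\}$ the $i$-th \emph{front}.

For a real form $v$, let $\mathcal G_v$ be the generator that flips a minimum $x$ at rate $r_x(\eta)v_x(\eta)^+$ and a maximum $x$ at rate $r_x(\eta)v_x(\eta^x)^-$. By \eqref{eq:ibp},
\begin{equation}\label{eq:adjoint}
\pi(\mathcal G_vF)=\pi(F\,\delta v).
\end{equation}
Start from $\pi$ and run $\mathcal G_{v^1},\dots,\mathcal G_{v^M}$ in this order, each for time $s$. Let $\nu$ be the final law. All rates are $O(R^2)$ and have range $O(R)$. Stage $i$ reads and changes only the configuration in $B_i$.

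\emph{Step 1: equilibrium persists.} Run one of these generators, or $\mathcal G_{1\otimes J^R}$, for time $s$ starting from $\pi$. Outside an event of negligible probability, the initial configuration has no run of length $R/(4A)$, for any fixed $A$. Moreover, some vertical segment of length $R$ sees $A$ flips with probability at most $L^2(CR^3s)^A$. It follows that the appearance of a run of length $R/2$ has negligible probability. As long as there is no such run, $J^R$ may be replaced by $J$.

By Lemma~\ref{lem:divfree} and \eqref{eq:adjoint}, $\mathcal G_{1\otimes J}$ preserves $\pi$. Hence $\mathcal G_{1\otimes J^R}$ preserves $\pi$ up to a negligible error. Couple it with $\mathcal G_{v^i}$ through common Poisson clocks. A discrepancy can reach $B_{i+1}$ only along a chain of at least $\kappa R$ rings. This has probability at most $L^2(CR^4s)^{\kappa R}$, which is negligible.

By induction on $i$, the law of the configuration in $B_{i+1}$ is negligibly close to $\pi$ in total variation, at each time up to the end of stage $i$. When computing expectations of functions of $B_i$ during stage $i$, we may therefore assume that this stage starts from $\pi$.

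\emph{Step 2: entropy.} Fix $i$, and write $\mathcal G=\mathcal G_{v^i}$ and $Y=\delta v^i$. Let $\nu_t=f_t\pi$ be the law during stage $i$. The inequality $\log x\le x-1$ and \eqref{eq:adjoint} give
\[
\frac{\dd}{\dd t}\operatorname{Ent}(\nu_t|\pi)\le\pi(\mathcal Gf_t)=\nu_t(Y).
\]
We have $\pi(Y)=0$ and $\pi(\mathcal GY)=\pi(Y^2)$. By Lemma~\ref{lem:divfree}, in the absence of long runs only flips within distance $O(R)$ of the front change $Y$. So, up to negligible errors, $\mathcal GY$ is a sum of $O(LN)$ terms of polylogarithmic size and range. The expectation of this sum changes at speed at most $L\log^CL$. The entropy gained in stage $i$ is therefore at most
\[
\tfrac12s^2\pi(Y^2)+s^3L\log^CL .
\]

In $\pi(Y^2)$ we may again replace $J^R$ by $J$. The torus versions of the functions $C_{uv}$ satisfy \eqref{eq:sumrule} and uniform exponential bounds. By Proposition~\ref{prop:unique} they converge to their infinite-volume values. Expanding as in \eqref{eq:bounded} and using Taylor's formula, we get
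\[
\pi(Y^2)=\big(\sfa_n(g)+o(1)\big)\sum_x\zeta_i'(\theta(x))^2=\big(\sfa_n(g)+o(1)\big)\frac{2L}N\int\chi'^2 .
\]
Summing over the stages gives, with an absolute constant $C_0$,
\begin{equation}\label{eq:entropy}
\operatorname{Ent}(\nu|\pi)\le C_0\big(\sfa_n(g)+o(1)\big)\tau^2 .
\end{equation}

\emph{Step 3: displacement.} Fix a site $x_*$ with $\theta(x_*)=L/2$, and let $I$ be the signed number of flips there. By Step 1, the configuration near $x_*$ is negligibly close to equilibrium at each time. So the compensator of $I$ has mean $(\Jb+o(1))\tau$ and second moment at most $C\tau^2$. The martingale part has variance at most $C\tau$. These constants depend only on $c$ and $p$. By the Paley--Zygmund inequality, $I\ge\Jb\tau/2$ with probability at least $2\kappa_0$, where $\kappa_0=\kappa_0(c,p)>0$.

No flip occurs in $B_*=\{|\theta|\le N\}$. Let $h'$ be an independent sample of $\pi$. By Lemma~\ref{lem:azuma} and Step 1, with probability tending to one the height minus $q\cdot x/L$ oscillates by at most $L^{2/3}$ in each of three cases: the initial configuration, the configuration $h'$, and the final configuration $h$ restricted to $B_{M+1}$.

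Let $D=h-h'$ and $j=\lfloor\Jb\tau/20\rfloor$. Since $\tau\gg L^{2/3}$, the event
\[
E=\Big\{\min_{B_{M+1}}D-\max_{B_*}D\ge8j+8\Big\}
\]
has probability at least $\kappa_0$ under $\nu\otimes\pi$. The entropy inequality then gives
\begin{equation}\label{eq:costE}
-\log\bP_q(E)\le\kappa_0^{-1}\big(\operatorname{Ent}(\nu|\pi)+\log2\big).
\end{equation}

\emph{Step 4: level lines.} On $E$, at least $2j$ intervals $[4m,4m+4]$ lie between $\max_{B_*}D$ and $\min_{B_{M+1}}D$. Fix one of them, and consider the strip where $\theta>0$ between $B_*$ and $B_{M+1}$. Sum $\beta_C$ over the clusters in this strip on which $4m<D<4m+4$. The sum equals the gradient of $(D\vee4m)\wedge(4m+4)$ on the strip, and vanishes elsewhere. Its class is therefore $4n$.

By the proof of Proposition~\ref{prop:torus}, at least one of these clusters has class $\pm4n$. Hence $\cN_n\ge2j$ on $E$. The proposition follows from \eqref{eq:entropy} and \eqref{eq:costE}.
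\end{proof}

\appendix
\section{Uniqueness of the tilted Gibbs measure}\label{app}

We prove Proposition~\ref{prop:unique}. The argument follows \cite[Chapter 8]{Sh}, except that the flow is used to exclude smooth phases.

Let $\pi$ be a tame measure, and let $\pi'$ be any translation-invariant Gibbs measure of slope $p$. It is enough to prove that $\pi'=\pi$, since this applies in particular to the limit points of $\pi_{L,q}$. Let $\nu$ be the law of the decorated pair built from $\pi\otimes\pi'$, with $\sigma(0)$ uniform. It is a Gibbs measure for the weights of Section~\ref{sec:swap}, so it is invariant under swaps of finite clusters. If all clusters are finite, swapping all of them exchanges $\eta$ and $\eta'$, and $\pi=\pi'$. We must therefore exclude infinite clusters.

\emph{Step 1: variational principle.} Let $\mathcal M$ be the set of translation-invariant laws of decorated pairs in which both heights have slope $p$. For $\rho\in\mathcal M$, let $\mathcal F(\rho)$ be the specific entropy plus the mean logarithmic weight of a plaquette.

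Let $Z_N$ be the partition function of the pair in $\Lambda_N$, with the sampled boundary values. Then $\mathcal F(\rho)\le\liminf|\Lambda_N|^{-1}\rho(\log Z_N)$. If $\rho$ is Gibbs, the right side is a limit and equality holds.

Take boundary values on $\partial\Lambda_N$ and on $\partial\Lambda_{(1+\eps)N}$, both within $o(N)$ of $p\cdot x$. Since $p\in\cP$, they are joined by a height function in the annulus. As $c\ge1$, the first partition function is at most the second. Letting $\eps\to0$, we see that $\nu$ maximises $\mathcal F$ on $\mathcal M$.

Conversely, every maximiser is Gibbs, by the classical argument \cite[Section 15.4]{Ge}. Indeed, if the Gibbs property fails in some box, resample the configuration in a sparse periodic array of such boxes and average over translations. This increases $\mathcal F$ strictly and does not change the slopes.

\emph{Step 2: random swaps.} Let $\tilde\nu$ be obtained from $\nu$ by swapping each infinite cluster independently with probability $\frac12$. Then $\tilde\nu$ is invariant under swaps of all clusters.

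The primitive of each $\beta_C$ oscillates by at most $4$. So under $\tilde\nu$, the difference $D(x)-D(0)$ is a sum of at most $|x|_1+1$ bounded terms with independent signs. By Hoeffding's inequality and Borel--Cantelli, $D(x)=o(|x|)$. Swaps do not change $\eta+\eta'$, so $\tilde\nu\in\mathcal M$.

Swaps preserve the weights. The configurations in $\Lambda_N$ before and after swapping determine each other, given $O(N)$ signs on the boundary. Hence $\mathcal F(\tilde\nu)=\mathcal F(\nu)$, and $\tilde\nu$ is Gibbs.

\emph{Step 3: there are at most two infinite clusters.} Suppose that, with positive $\tilde\nu$-probability, a box $B$ meets three infinite clusters. The gradient of $\operatorname{dist}(D,8\Z)$ has the form $\sum_C\pm\beta_C$. After swapping some of the clusters that meet $B$, we may thus assume that $0<D<4$ on all three.

Modify $h$ by Lemma~\ref{lem:surgery}(a) with $g=h'+1$, and keep every bond that is still allowed. This moves $D$ towards $1$ everywhere and makes it equal to $1$ on $B$. The three clusters stay connected and merge into one. Choose a finite connected subset of the new cluster that contains all of its sites in the modified region. Removing this subset leaves at least three infinite components.

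As $\tilde\nu$ is Gibbs, such trifurcations have positive probability. This contradicts the counting argument of Burton and Keane \cite{BK}. The clusters have the same law under $\nu$ and $\tilde\nu$, so the bound holds under $\nu$ as well.

\emph{Step 4: there is no infinite cluster.} Let $\mathcal S$ be the event that the empirical distribution of $D$ on $\Lambda_N$ converges to a probability measure on $\Z$. On $\mathcal S$, let $m$ be the lower median of the limit. The event $\mathcal S$ is translation invariant, and flips change neither $\mathcal S$ nor $m$.

Suppose that there are one or two infinite clusters. The minimum of $D$ over them is finite, and subtracting it from $D$ gives a stationary field. By the ergodic theorem, $\mathcal S$ then occurs. It remains to show that $\nu(\mathcal S)=0$.

Let $\psi(t)=(t\vee-K)\wedge K$, and set $F_N=\ic_{\mathcal S}|\Lambda_N|^{-1}\sum_{x\in\Lambda_N}\psi(D(x)-m)$. These functions converge boundedly to a limit $F_\infty$, which flips do not affect. Integrate by parts in the variable $\eta$, using \eqref{eq:ibp}. This gives
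\[
\nu\big(rJ\,[\psi(D(0)-m+1)-\psi(D(0)-m)];\mathcal S\cap A_0\big)=\nu\big((F_N-F_\infty)\,\delta(\zeta^N\otimes J)\big).
\]
The right side tends to zero by \eqref{eq:bounded}. Letting $K\to\infty$, we find $\nu(rJ;\mathcal S\cap A_0)=0$. Since $\pi$ is ergodic and $\mathcal S$ is translation invariant, this quantity equals $\Jb\,\nu(\mathcal S)$. By Proposition~\ref{prop:drift}, $\nu(\mathcal S)=0$. \qed

\begin{thebibliography}{99}
\bibitem{AT} A. Aggarwal and F. Toninelli, \emph{Mixing times for Glauber dynamics of lozenge tilings of the hexagon}, arXiv:2605.26664.
\bibitem{AW} S. Armstrong and W. Wu, \emph{$C^2$ regularity of the surface tension for the $\nabla\phi$ interface model}, Comm. Pure Appl. Math. 75 (2022).
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, \emph{Conformal invariance of the six-vertex model's height function}, arXiv:2610.07454.
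\bibitem{BS} K. Bannai and M. Sasada, \emph{Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice}, arXiv:2111.08934.
\bibitem{BB} A. Borodin and A. Bufetov, \emph{An irreversible local Markov chain that preserves the six vertex model on a torus}, Ann. Inst. Henri Poincar\'e Probab. Stat. 53 (2017), arXiv:1509.05070.
\bibitem{BK} R. M. Burton and M. Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. 121 (1989).
\bibitem{CGT} G. Cannizzaro, H. Giles and F. Toninelli, \emph{The dynamical bead model}, arXiv:2610.25348.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.
\bibitem{Fo} R. Forman, \emph{Bochner's method for cell complexes and combinatorial Ricci curvature}, Discrete Comput. Geom. 29 (2003).
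\bibitem{FS} T. Funaki and H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).
\bibitem{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., De Gruyter, 2011.
\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. 29 (2001).
\bibitem{GMT} A. Giuliani, V. Mastropietro and F. Toninelli, \emph{Non-integrable dimers: universal fluctuations of tilted height profiles}, Comm. Math. Phys. 377 (2020).
\bibitem{GP} A. Glazman and R. Peled, \emph{On the transition between the disordered and antiferroelectric phases of the 6-vertex model}, Electron. J. Probab. 28 (2023).
\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).
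\bibitem{LaT} P. Lammers and M. Tassy, \emph{Macroscopic behavior of Lipschitz random surfaces}, arXiv:2004.15025.
\bibitem{LT} B. Laslier and F. Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, Comm. Math. Phys. 358 (2018), arXiv:1701.05100.
\bibitem{Li} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{LZ} T. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
\bibitem{NS} A. Naddaf and T. Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. 183 (1997).
\bibitem{OAI} OpenAI, \emph{The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$}, preprint, github.com/openai/math, 2026.
\bibitem{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).
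\bibitem{Sp} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. 71 (1993).
\bibitem{Su} B. Sutherland, \emph{Two-dimensional hydrogen bonded crystals without the ice rule}, J. Math. Phys. 11 (1970).
\bibitem{To} F. Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, Ann. Probab. 45 (2017).
\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. 283 (1993).
\bibitem{Wo} U. Wolff, \emph{Collective Monte Carlo updating for spin systems}, Phys. Rev. Lett. 62 (1989).
\end{thebibliography}

\end{document}
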